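\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\GM}{GM}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title{Radii of $p$-adic families of eigenforms}
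\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of magnitude of the modulus in the Gouv\^ea-Mazur problem at almost every weight. For any prime $p$ and any tame level, and for almost every $p$-adic integer weight, all cuspidal eigenforms of slope at most $h$ extend to Coleman families over a disc of radius $h^{-14-o(1)}$. At no weight can this radius exceed a constant times $h^{-1}$. We also give an effective radius for the family through each classical cuspidal eigenform of weight $k$ and slope less than $(k-1)/2$. For definite groups of any rank which are split at $p$, we prove at almost every weight that slopes are constant on a ball of polynomial radius, and that the congruences between eigenforms predicted by Gouv\^ea and Mazur hold with a logarithmic loss.
\end{abstract}

\tableofcontents

\section{Introduction}

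\subsection{Background and statement of main theorem}

Coleman proved in \cite{col97} that modular eigenforms of finite slope vary in $p$-adic analytic families parametrized by the weight. His families are defined over discs which are shrunk as needed in the course of the construction, so the proof does not say how large they are. The problem of finding their size is older than the families themselves, and goes back to the computations of Gouv\^ea and Mazur \cite{gm92}.

Let $p$ be any prime and $N$ a positive integer prime to $p$, and put $\Gamma=\Gamma_1(N)\cap\Gamma_0(p)$. The valuation $v$ and absolute value on $\C_p$ satisfy $v(p)=1$ and $|p|=1/p$, and $\OO$ is the ring of integers of $\C_p$. We fix an embedding $\overline{\Q}\subset\C_p$. The closure of the integers in weight space is the compact group
\[
\XX=\varprojlim_j\Z/(p-1)p^j\Z,
\]
and ``almost every'' refers to its Haar probability measure. For $\kappa\in\XX$ and $j\ge1$, let $D(\kappa,j)$ be the closed disc of weights $\kappa+(p-1)p^jy$ with $y\in\OO$, that is, of characters $z\mapsto z^\kappa\exp((p-1)p^jy\log z)$ of $\Z_p^\times$.

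Let $\T$ be the polynomial ring over $\Z$ in $U_p$, the diamond operators, and the $T_\ell$ for $\ell\nmid Np$. The \emph{slope} of an eigensystem $\theta:\T\to\C_p$ is $v(\theta(U_p))$. We write $\EE(\kappa,h)$ for the multiset of eigensystems of slope at most $h$ in the overconvergent cusp forms of level $\Gamma$ and weight $\kappa$, each counted with the dimension of its generalized eigenspace. If $k>h+1$ is an integer, then $\EE(k,h)$ is the multiset of eigensystems of slope at most $h$ in the classical space $S_k(\Gamma)$, by \cite{col96}.

\begin{defn}
Let $\GM(\kappa,h)$ be the least integer $j\ge1$ such that the multiset of slopes of $\EE(\kappa',h)$ is the same for all $\kappa'\in\XX$ with $\kappa'\equiv\kappa\pmod{(p-1)p^j}$.

We say that the forms of slope at most $h$ \emph{split} over a disc $D$ if there are ring homomorphisms $\Theta_1,\dotsc,\Theta_\nu:\T\to\OO(D)$, each with $v(\Theta_a(U_p))$ constant on $D$, whose specializations at every $\kappa'\in D$ are pairwise distinct and are exactly the eigensystems occurring in $\EE(\kappa',h)$. Let $\CS(\kappa,h)$ be the least integer $j\ge1$ such that they split over $D(\kappa,j)$, or $\infty$ if there is none.
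\end{defn}

Thus $\CS(\kappa,h)\le j$ says that every eigenform of weight $\kappa$ and slope at most $h$ lies in a Coleman family of constant slope and radius $p^{-j}$, and that these families are disjoint and account for all forms of slope at most $h$ over the disc. Multiplicities are constant along disjoint families, so $\GM\le\CS$.

\begin{conj}[Gouv\^ea-Mazur \cite{gm92}]
\label{gmconj}
Let $k,k'\ge2h+2$ be integers with $k\equiv k'\pmod{(p-1)p^j}$ and $j\ge h$. Then the slope $h$ has the same multiplicity in $S_k(\Gamma_0(Np))$ and in $S_{k'}(\Gamma_0(Np))$.
\end{conj}

Gouv\^ea and Mazur predicted in addition that the forms in question move in families, with corresponding members congruent modulo $p^{j+1}$. Wan \cite{wan98} proved for $p\ge5$ that $\GM(\kappa,h)=O(h^2)$, and Buzzard and Calegari \cite{bc04} showed that Conjecture~\ref{gmconj} is false as stated. On the other hand, Buzzard observed numerically that many families are far larger than predicted, with a modulus $j$ which seems to be linear in $\log h$ (see Section 3 of \cite{bg16}). Bergdall \cite{ber19} proved for $p>3$ that the modulus of a constant slope family through a classical form is at least of this order.

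We show that logarithmic growth is the rule, both for the slopes and for the families themselves.

\begin{thm}
\label{main}
Let $p$ and $N$ be arbitrary.
\begin{enumerate}
\item \label{main-upper} For almost every $\kappa\in\XX$, we have
\[
\limsup_{h\to\infty}\frac{\GM(\kappa,h)}{\log_ph}\le3
\qquad\text{and}\qquad
\limsup_{h\to\infty}\frac{\CS(\kappa,h)}{\log_ph}\le14.
\]
\item \label{main-lower} There is a constant $C$, depending only on $p$ and $N$, such that
\[
\CS(\kappa,h)\ge\GM(\kappa,h)\ge\log_ph-C
\]
for every $h\ge1$ and every $\kappa\in\XX$ (assumed even if $N\le2$).
\end{enumerate}
\end{thm}

\begin{rem}
One cannot hope for a logarithmic upper bound which is uniform in the weight. Bergdall \cite{ber19} bounds the modulus of the family through a $p$-new form below by minus the valuation of its $\mathcal L$-invariant, and in the cases treated by An \cite{an24} this is typically linear in the slope. We do not settle the question of whether $\GM(\kappa,h)=O(h)$ uniformly in $\kappa$.
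\end{rem}

The integers have measure zero in $\XX$, but the proof is quantitative and gives two statements about them as well.

\begin{thm}
\label{classical}
\begin{enumerate}
\item \label{classical-all} There is a constant $C$, depending only on $p$ and $N$, such that $\CS(k,h)\le Ck^3\log k$ for every integer $k\ge2$ and every $h<(k-1)/2$.
\item \label{classical-most} Let $0<14c<c'\le1$. The positive integers $k$ such that $\CS(k,k^c)\le c'\log_pk$ have natural density $1$.
\end{enumerate}
\end{thm}

Much of the argument works in any rank. Let $G$ be a connected reductive group over $\Q$ which is split over $\Q_p$ and has $G(\R)$ compact. Let $r$ be its rank and $d$ its number of positive roots. Fix a tame level, and take Iwahori level at $p$. The closure of the algebraic weights is now $\XX^r$, and for $\lambda\in\XX^r$ we define $\EE(\lambda,h)$ and $\GM(\lambda,h)$ as before (see Section~\ref{definite}).

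\begin{thm}
\label{higher}
For almost every $\lambda\in\XX^r$, the following statements hold.
\begin{enumerate}
\item \label{higher-slopes} We have $\limsup_{h\to\infty}\GM(\lambda,h)/\log_ph\le2d+1$.
\item \label{higher-cong} There is a constant $c(\lambda)$ with the following property. Let $h\ge1$, let $j\ge1$ be an integer, and put
\[
L=(6d+2)\log_ph+2\log_pj+c(\lambda).
\]
If $j\ge L$ and $\lambda'\in\XX^r$ satisfies $\lambda'\equiv\lambda\pmod{(p-1)p^j}$, then there is a slope-preserving bijection $\theta\mapsto\theta'$ from $\EE(\lambda,h)$ to $\EE(\lambda',h)$ such that $v(\theta(t)-\theta'(t))\ge j-L$ for every Hecke operator $t\in\T$.
\end{enumerate}
\end{thm}

The strongest earlier results on slopes come from the ghost conjecture. Liu, Truong, Xiao, and Zhao \cite{ltxz} proved it for $p\ge11$ and absolutely irreducible residual representations which are reducible and very generic at $p$, and Ren \cite{ren22} deduced a form of Conjecture~\ref{gmconj} for those representations. Wang \cite{wang26} has extended the ghost theorem to some non-generic cases. Where they apply, these theorems give the slopes exactly and in all weights. But they concern Newton polygons, and constancy of the Newton polygon does not stop several families of the same slope from ramifying into one another. We know of no earlier general upper bound for $\CS$ in positive slope.

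For other groups, local constancy of slope multiplicities was studied by Pande \cite{pande} and Mahnkopf \cite{mah13}. Mahnkopf also obtained congruences between eigensystems modulo $p^{a(j+1)+b}$, with constants $a$ and $b$ depending on the slope. Wan's argument gives $\GM(\lambda,h)=O(h^{d+1})$, as we recall in Proposition~\ref{slopes}. We have not found a logarithmic bound in the literature in this generality.

\subsection{Proof outline}

The automorphic input for Theorem~\ref{higher} is a lower bound of order $n^{1+1/d}$ for the Newton polygon of $U_p$. Because of it, the slopes up to $h$ are decided by $O(h^d)$ coefficients of the characteristic series, each of valuation $O(h^{d+1})$. Wan uses this valuation as a modulus. We use it to bound the number of zeros of the coefficient, so that only its logarithm enters the modulus once we stay away from those zeros.

To pass from slopes to families, we work over a disc on which the slopes are constant, and take three steps.
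\begin{enumerate}
\item Choose a classical weight in the disc whose size is polynomial in $h$. There the discriminant of a suitable Hecke operator divides a nonzero integer of controlled size, so its valuation is polynomial in $h$.
\item Deduce that the discriminant has polynomially many zeros, so that the eigencurve is \'etale over most discs of polynomial radius.
\item Split the resulting \'etale cover. A cover of a $p$-adic disc need not be trivial, but if its degree is $n$, it becomes trivial when the radius is divided by about $n^2$. Estimates of this kind are due to Dwork and Robba \cite{dr79}.
\end{enumerate}
The first step uses multiplicity one. For a general group we perturb the Hecke polynomial instead, by an amount too small to affect the congruence being proved. This is the origin of the term $\log_pj$ in Theorem~\ref{higher}.

For the lower bound in Theorem~\ref{main}, we play the bound on the Newton polygon against a count of classical forms whose slopes are controlled, as Liu-Wan-Xiao \cite{lwx17} and Ye \cite{ye20} do near the boundary of weight space. Here the classical forms are the $p$-new forms.

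\section{Organization}

Section~\ref{setup} isolates the properties of overconvergent forms that we use and checks them in our two settings. Section~\ref{analysis} contains the $p$-adic analysis. Theorems~\ref{main}, \ref{classical}, and \ref{higher} are proved in Section~\ref{bounds}. Section~\ref{geometry} gives consequences for the eigencurve and for the set of weights at which Conjecture~\ref{gmconj} fails.

Constants implied by $\ll$ and $O(\cdot)$ depend only on $p$ and the family of forms under discussion (that is, on the group, the level, and the choice of $U_p$), unless we say otherwise.

\section{Families of overconvergent forms}
\label{setup}

We state our hypotheses in Section~\ref{axioms} and give a criterion for the main one in Section~\ref{counting}. We verify them for cusp forms in Section~\ref{cusp} and for definite groups in Section~\ref{definite}.

\subsection{Hecke families of polynomial growth}
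\label{axioms}

For $j\ge0$, a \emph{ball of level $j$} is a closed polydisc $a+p^j\OO^r$ with $a\in\Z_p^r$. There are $p^{rj}$ of them. We also regard $p^{-1}\OO^r$ as a ball of level $-1$. We write $\|f\|_B$ for the supremum norm of an analytic function $f$ on a ball $B$. It is equal to the Gauss norm in the coordinate $y$ given by $x=a+p^jy$.

Let $\MM$ be a Banach module over the ring of analytic functions on $p^{-1}\OO^r$, with the property (Pr) of \cite{buz07}. Let $\T$ be a countable commutative ring acting on $\MM$ by continuous linear maps, and let $U\in\T$ act compactly. Write
\[
\det(1-XU\mid\MM)=\sum_{n\ge0}c_n(x)X^n,
\]
and let $\EE(x,h)$ be the multiset of eigensystems $\theta$ in the fiber $\MM_x$ with $v(\theta(U))\le h$.

\begin{defn}
We call $(\MM,\T,U)$ a \emph{Hecke family of growth $d$} if
\begin{itemize}
\item[(H1)] every eigensystem of finite slope at every $x\in p^{-1}\OO^r$ takes values in $\OO$, and
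\item[(H2)] there is a constant $A$ such that $\#\EE(x,h)\le A(h+1)^d$ for all $h\ge0$ and $x\in\Z_p^r$.
\end{itemize}
\end{defn}

By (H1), each $c_n$ has norm at most $1$ on $p^{-1}\OO^r$. We call a ball $B$ \emph{$h$-good} if the multiset of slopes of $\EE(x,h)$ is the same for all $x\in B$. We will use the following consequence of Coleman's Riesz theory (\cite[Sections A4--A5]{col97}, \cite[Sections 3--5]{buz07}). If $B$ is $h$-good, then for each slope $\alpha\le h$ the restriction of $\MM$ to $B$ has a $\T$-stable direct summand $V_\alpha$, finite and projective over $\OO(B)$, whose fiber at every $x\in B$ is the slope $\alpha$ subspace of $\MM_x$.

\subsection{Counting eigenvalues}
\label{counting}

Bounds such as (H2) are well known; see \cite{wan98}, \cite{buz01}, and \cite{mah14}, and \cite{ye20} for the corresponding exponent near the boundary for unitary groups. We recall the argument, in order to cover all $p$ with the exponent we need.

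\begin{lem}
\label{count}
Let $V$ be a closed subspace of an orthonormalizable Banach space $W$ over $\C_p$, and $U:V\to V$ a compact operator of norm at most $1$. Suppose that for each integer $m\ge1$ there is $R_m:V\to W$ of rank at most $A_0m^d$ with $\|U-R_m\|\le|p|^m$. Then $U$ has at most $2A_0(2h+1)^d$ eigenvalues of valuation at most $h$.
\end{lem}

\begin{proof}
Let $e_1,\dotsc,e_n$ be an orthonormal basis of the subspace of slope at most $h$, and put $m=\lfloor2h\rfloor+1$. The norm of $Ue_1\wedge\dotsb\wedge Ue_n$ is at least $|p|^{nh}$. Expand it using $U=R_m+(U-R_m)$. A nonzero term involves $R_m$ at most $A_0m^d$ times, so $m(n-A_0m^d)\le nh\le nm/2$. Hence $n\le2A_0m^d$.
\end{proof}

\subsection{Cusp forms}
\label{cusp}

Cover $\XX$ by finitely many cosets $k_0+(p-1)p^2\Z_p$ with $k_0\in\Z$, and on each use the coordinate $x$ given by $\kappa=k_0+(p-1)p^2x$. A ball of level $j$ is then a disc $D(\kappa,j+2)$. Overconvergent cusp forms of a fixed small radius of overconvergence form a module $\MM$ as above, with $U=U_p$ (\cite{col97}, \cite{buz07}). It satisfies (H1), because $q$-expansions are bounded and the Hecke operators do not increase their norms.

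We check (H2) with $d=1$, following Buzzard \cite{buz01}. For fixed $h$, the number $\#\EE(x,h)$ is locally constant in $x$, since only finitely many $c_n$ affect it. So it suffices to treat integer weights $k>h+1$, where the forms are classical. Let $L_k=\Sym^{k-2}\C_p^2$ with its standard norm, and let $V$ be the space of $1$-cocycles $\Gamma\to L_k$. Evaluation on $g$ generators of $\Gamma$ embeds $V$ in $W=L_k^g$, and evaluation at any element of $\Gamma$ then has norm at most $1$. The operator $U_p$ on $H^1(\Gamma,L_k)$ lifts to $V$ by a formula
\[
(U_p\varphi)(\gamma)=\sum_{i=1}^p\beta_i\,\varphi(\gamma^{(i)}),
\]
with $\gamma^{(i)}\in\Gamma$ and integer matrices $\beta_i$ of determinant $p$. Each $\beta_i$ has elementary divisors $1,p,\dotsc,p^{k-2}$ on $L_k$, so it is within $|p|^m$ of an operator of rank at most $m$. Lemma~\ref{count} applies with $A_0=gp$, and (H2) follows from the Eichler-Shimura isomorphism.

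\subsection{Definite groups}
\label{definite}

Let $G$ be as in the introduction. Choose a Borel subgroup and a split maximal torus of $G$ over $\Q_p$, with character lattice $\Z^r$, and a compatible Iwahori subgroup. Let $U$ be the integrally normalized Hecke operator attached to $\mu(p)$, where $\mu$ is a regular cocharacter in the contracting chamber. Let $\T$ be generated by $U$ and the $\Z$-valued spherical Hecke algebras at the primes $\ell\neq p$ where the level is hyperspecial.

On each coset $\lambda_0+(p-1)p^2\Z_p^r$ of $\XX^r$, use the coordinate given by $\lambda=\lambda_0+(p-1)p^2x$. We take for $\MM$ the module of analytic automorphic forms of Chenevier \cite{che04} (for unitary groups) and Loeffler \cite{loe11} (in general). At an algebraic dominant weight which is far enough from the walls in terms of $h$, its eigensystems of slope at most $h$ are the classical ones.

A fiber of $\MM$ is a closed subspace of a finite direct sum of copies of $\C_p\langle z_1,\dotsc,z_d\rangle$, where the $z_i$ are root coordinates on a maximal unipotent subgroup. The Hecke operators have norm at most $1$, which gives (H1). The operator $U$ is given by a matrix whose entries are sums of operators $k\circ u\circ k'$, the number of terms being independent of the weight. Here $k$ and $k'$ are isometries coming from the Iwahori subgroup, and $u$ is a substitution $z_i\mapsto p^{a_i}z_i$ with all $a_i\ge1$. There are at most $m^d$ monomials of degree less than $m$, so $u$ is within $|p|^m$ of an operator of rank at most $m^d$. Lemma~\ref{count} gives (H2).

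\section{Analytic functions on $p$-adic balls}
\label{analysis}

In Section~\ref{zeros}, we bound the number of small balls on which a function can vanish. In Section~\ref{roots}, we study how the roots of a polynomial depend on its coefficients. Throughout, $K$ is a complete algebraically closed extension of $\C_p$. Functions may have coefficients in $K$, but balls keep their centers in $\Z_p^r$.

\subsection{Zeros and values}
\label{zeros}

Let $f\neq0$ be analytic on a ball $B=a+p^j\OO^r$. Expand $f(a+p^jy)$ in powers of $y$, and let $\deg_Bf$ be the largest total degree of a monomial whose coefficient has absolute value $\|f\|_B$. If $\deg_Bf=0$, then $f$ is a unit of constant absolute value on $B$. The next lemma is a variant of the estimates of Cartan type used in $p$-adic metric Diophantine approximation \cite{kt07}.

\begin{lem}
\label{cartan}
Let $B'\subset B$ be balls of levels $j+1$ and $j$. Suppose that $\|f\|_B\le1$ and $\|f\|_{B'}\ge|p|^V$. Then $f$ is a unit on all but a proportion at most $Vp^{-i}$ of the balls of level $j+1+i$ contained in $B'$.
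\end{lem}

\begin{proof}
Use a common center for $B$ and $B'$. Passing from $B$ to $B'$ multiplies the coefficient of $y^I$ by $p^{|I|}$, so $\deg_{B'}f\le V$.

Now let $B_0\subset B'$ be any ball, and let $B_b$, for $b\in\F_p^r$, be its sub-balls of the next level. Scale $f$ to have norm $1$ on $B_0$, and let $\bar f$ be its reduction, a polynomial of degree $\deg_{B_0}f$. Put $m=\mult_b\bar f$. In the coordinate of $B_0$, the expansion of $f$ about the center of $B_b$ has integral coefficients, and has a unit coefficient in degree $m$. After rescaling to $B_b$, that coefficient has valuation $m$, and all those of higher degree have larger valuation. So $\deg_{B_b}f\le\mult_b\bar f$.

The Schwartz-Zippel lemma with multiplicities \cite{dkss} says that a nonzero polynomial $P$ in $r$ variables over a field satisfies $\sum_{b\in S^r}\mult_bP\le(\#S)^{r-1}\deg P$ for each finite subset $S$ of the field. Therefore
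\[
\sum_{b\in\F_p^r}\deg_{B_b}f\le p^{r-1}\deg_{B_0}f.
\]
By induction, the degrees of $f$ on the $p^{ri}$ balls of level $j+1+i$ in $B'$ add up to at most $Vp^{(r-1)i}$. At most this many of them are nonzero.
\end{proof}

\begin{lem}
\label{interp}
Suppose that $f$ has norm at most $1$ on $p^{-1}\OO^r$, and that $v(f(x))\ge V$ for all $x\in\Z_p^r$. Then $v(f(x))\ge2^{-r}V$ for all $x\in\OO^r$.
\end{lem}

\begin{proof}
Treating one variable at a time, we may assume that $r=1$ and $V>0$. Put $m=\lceil V/2\rceil$. Weierstrass division gives
\[
f(x)=\sum_{i<m}(\Delta^if)(0)\binom xi+g(x)\prod_{i<m}(px-pi),
\]
where $\Delta$ is the forward difference operator and $g$ has norm at most $1$. For $x\in\OO$, the $i$th term of the sum has valuation at least $V-v(i!)\ge V-(m-1)\ge V/2$. The last term has valuation at least $m$.
\end{proof}

\subsection{Roots of polynomials}
\label{roots}

The following is a form of the estimate of Dwork and Robba \cite{dr79} for the radius of convergence of an algebraic function. We need several variables and a radius polynomial in the degree, so we include a proof. It uses Dwork's method of transfer from a generic point.

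\begin{prop}
\label{split}
Let $Q\in K\langle y_1,\dotsc,y_r\rangle[Y]$ be monic of degree $n\ge1$, with coefficients of norm at most $1$ and with discriminant a unit. If $p^i>n^2$, then on every closed polydisc of radius $p^{-i}$ inside the unit polydisc we have $Q=\prod_{a=1}^n(Y-g_a)$, with $g_a$ analytic of norm at most $1$.
\end{prop}

\begin{proof}
Let $F$ be the completion of the fraction field of $K\langle y\rangle$ for the Gauss norm, $\bar F$ an algebraic closure of $F$, and $\Omega$ the completion of $\bar F$. For $f\in K\langle y\rangle$, put
\[
\tau(f)=f(y+z)\in\Omega[[z_1,\dotsc,z_r]].
\]
This series has constant term $f$, and all its coefficients have absolute value at most $|f|$. So $\tau$ extends to $F$ with the same two properties. By Hensel's lemma in $\Omega[[z]]$, it extends uniquely to a ring homomorphism $\tau:\bar F\to\Omega[[z]]$ with $\tau(f)(0)=f$.

For $0<\rho\le1$, let $F_\rho$ be the set of $f\in\bar F$ such that $\tau(f)$ converges on the open polydisc of radius $\rho$. This is a ring between $F$ and $\bar F$, hence a field. For $0\neq f\in F_\rho$, the series $\tau(f)$ is therefore invertible on that polydisc, and so
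\begin{equation}
\label{taylor}
\tau(f)=f\cdot\Big(1+\sum_{I\neq0}b_Iz^I\Big)\qquad\text{with }|b_I|\le\rho^{-|I|}.
\end{equation}
The binomial series $(1+w)^{1/p}$ converges for $|w|<|p|^{p/(p-1)}$, and $p/(p-1)\le2$. It follows that the $p$th roots of $f$ lie in $F_{\rho/p^2}$.

The field $F_1$ contains the maximal unramified extension $F^{ur}$ of $F$. Indeed, if $f$ is a root of a monic polynomial over the integers of $F$ with separable reduction, then Hensel's lemma gives $\tau(f)\in\OO_\Omega[[z]]$. The value group of $F$ is divisible, so $F^{ur}$ is also the maximal tamely ramified extension, and its absolute Galois group is pro-$p$. An extension of $F^{ur}$ of degree at most $n$ is thus a tower of at most $\log_pn$ cyclic extensions of degree $p$, each generated by a $p$th root. We conclude that all the roots of $Q$ lie in $F_\rho$ for $\rho=n^{-2}$.

The algebra $R=K\langle y\rangle[Y]/(Q)$ is finite \'etale over $K\langle y\rangle$, so the partial derivatives extend to it. Put $Y_I=\partial^IY/I!\in R$. For each root $f\in\bar F$ of $Q$, the map $Y\mapsto f$ takes $\sum_IY_Iz^I$ to $\tau(f)$, by the uniqueness in Hensel's lemma. Since $|f|\le1$, equation (\ref{taylor}) shows that all roots of the characteristic polynomial of $Y_I$ over $K\langle y\rangle$ have absolute value at most $\rho^{-|I|}$. Their $m$th elementary symmetric function has Gauss norm at most $\rho^{-m|I|}$, and hence satisfies the same bound at every point $b$ of the unit polydisc. So $|Y_I(b,\eta)|\le\rho^{-|I|}$ for each of the $n$ distinct roots $\eta$ of $Q(b,Y)$. The formal solutions $\sum_IY_I(b,\eta)(y-b)^I$ of $Q=0$ therefore converge, and are bounded by $1$, for $|y-b|\le p^{-i}<\rho$.
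\end{proof}

\begin{lem}
\label{match}
Let $Q,Q'\in\OO_K[Y]$ be monic of degree $n$ and congruent modulo $p^{nJ+1}$. Then there is a bijection between their multisets of roots under which corresponding roots are congruent modulo $p^J$.
\end{lem}

\begin{proof}
Let $b\in\OO_K$. The polynomial $Q(b+p^JY)$ has leading coefficient $p^{nJ}$, so its Gauss norm is larger than that of its difference with $Q'(b+p^JY)$. Hence $Q$ and $Q'$ have the same number of roots in $b+p^J\OO_K$.
\end{proof}

\section{Bounds on the radius}
\label{bounds}

Sections~\ref{slopesec} and~\ref{congsec} concern an arbitrary Hecke family of growth $d$, and prove Theorem~\ref{higher}. We then return to cusp forms. We prove the upper bounds for $\CS$ in Section~\ref{familysec} and the lower bound in Section~\ref{lowersec}.

\subsection{Local constancy of slopes}
\label{slopesec}

\begin{prop}
\label{slopes}
There is a constant $C$ such that the following hold for all $h\ge1$ and $j\ge0$.
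\begin{enumerate}
\item \label{slopes-most} All but a proportion at most $Ch^{2d+1}p^{-j}$ of the balls of level $j$ are $h$-good.
\item \label{slopes-all} If $j\ge Ch^{d+1}$, all balls of level $j$ are $h$-good.
\end{enumerate}
\end{prop}

\begin{proof}
By (H2), the $i$th slope at a point $x\in\Z_p^r$ is at least $(i/A)^{1/d}-1$. So $v(c_n(x))\ge an^{1+1/d}-n$ on $\Z_p^r$ for a constant $a>0$. By Lemma~\ref{interp}, there is $n_0\ll h^d$ such that $v(c_n(x))>nh$ for all $n>n_0$ and $x\in\OO^r$.

The part of the Newton polygon with slopes at most $h$ is determined by those points $(n,v(c_n(x)))$ which satisfy $v(c_n(x))\le nh$. Let $S$ be the set of $n$ with $1\le n\le n_0$ and $\|c_n\|_{\OO^r}\ge|p|^{nh}$. No other positive $n$ contributes such a point at any $x\in\OO^r$. So a ball is $h$-good as soon as $c_n$ is a unit on it for every $n\in S$. By Lemma~\ref{cartan}, applied to the balls of levels $-1$ and $0$, this fails for a proportion at most
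\[
\sum_{n\in S}nh\,p^{-j}\le n_0^2h\,p^{-j}
\]
of the balls of level $j$. This proves Part~\ref{slopes-most}.

Part~\ref{slopes-all} is Wan's argument. If $x$ and $x'$ lie in a ball of level $j\ge n_0h$, then $v(c_n(x)-c_n(x'))\ge j+1>nh$ for all $n\le n_0$. So the relevant points are the same at $x$ and $x'$.
\end{proof}

\begin{proof}[Proof of Part~\ref{higher-slopes} of Theorem~\ref{higher}]
For each integer $s\ge1$, take $h=2^s$, and let $j_s$ be the least integer with $p^{j_s}\ge s^2h^{2d+1}$. By Proposition~\ref{slopes}, the set of $\lambda$ with $\GM(\lambda,2^s)>j_s+2$ has measure $O(s^{-2})$. By the Borel-Cantelli lemma, almost every $\lambda$ lies in only finitely many of these sets. Since $\GM(\lambda,h)$ is nondecreasing in $h$, the claim follows.
\end{proof}

With $d=1$, the same proof gives the first inequality in Part~\ref{main-upper} of Theorem~\ref{main}.

\subsection{Congruences between systems of eigenvalues}
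\label{congsec}

\begin{prop}
\label{cong}
Let $h\ge1$, let $J\ge1$ be an integer, and let $0<\eps<1$. There are an integer $\ell\ge0$ with
\[
p^\ell\ll h^{6d+1}J\eps^{-2}
\]
and a union $E\subset\Z_p^r$ of classes modulo $p^\ell$, of measure at most $\eps$, with the following property. Suppose that $\ell\le j\le J$, and that $x,x'\in\Z_p^r$ satisfy $x\notin E$ and $x'\equiv x\pmod{p^j}$. Then there is a slope-preserving bijection $\theta\mapsto\theta'$ from $\EE(x,h)$ to $\EE(x',h)$ such that $v(\theta(t)-\theta'(t))\ge j-\ell$ for all $t\in\T$.
\end{prop}

\begin{proof}
Put $n=A(h+1)^d$. With $C$ as in Proposition~\ref{slopes}, let $\ell_1,\ell_2,\ell_3$ be the least nonnegative integers such that
\[
Ch^{2d+1}p^{-\ell_1}\le\eps/2,\qquad2n^2Jp^{-\ell_2}\le\eps/2,\qquad p^{\ell_3}>n^2.
\]
Then $\ell=\ell_1+1+\ell_2+\ell_3$ has the stated size.

Enumerate $\T$ as $t_1,t_2,\dotsc$. We first treat the operators $t_1,\dotsc,t_m$ for a fixed $m$. Let $K$ be a completed algebraic closure of $\C_p(u_0,u_1,\dotsc,u_m)$ with its Gauss norm. Let $B$ be an $h$-good ball of level $\ell_1$. For each slope $\alpha\le h$ occurring over $B$, let $n_\alpha$ be the rank of $V_\alpha$, so that $\sum n_\alpha\le n$. Put
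\[
Q_\alpha=\det\Big(Y-\sum_{i=1}^mu_it_i\Bigm|V_\alpha\Big),
\qquad
\tilde Q_\alpha=Q_\alpha+u_0\,p^{n_\alpha J+1}.
\]
The roots of $Q_\alpha$ at $x$ are the elements $\sum_iu_i\theta(t_i)$, for $\theta\in\EE(x,h)$ of slope $\alpha$. By (H1), the coefficients of both polynomials have norm at most $1$ on $B$.

For a monic polynomial $Q$ of degree $e$, the discriminant of $Q+c$ is a polynomial in $c$ of degree $e-1$ with leading coefficient $\pm e^e$. At any $x\in B\cap\Z_p^r$, the coefficient of $u_0^{n_\alpha-1}$ therefore gives
\[
v(\disc\tilde Q_\alpha(x))\le n_\alpha v(n_\alpha)+(n_\alpha-1)(n_\alpha J+1)\le2n_\alpha^2J.
\]
So $\delta=\prod_\alpha\disc\tilde Q_\alpha$ has norm at most $1$ on $B$, and norm at least $|p|^{2n^2J}$ on each sub-ball of level $\ell_1+1$. By Lemma~\ref{cartan}, $\delta$ is a unit on all but a proportion at most $\eps/2$ of the sub-balls of $B$ of level $\ell_1+1+\ell_2$. Let $E_m$ be the set of points of $\Z_p^r$ lying in one of these exceptional sub-balls, for some $B$, or in a ball of level $\ell_1$ which is not $h$-good. Its measure is at most $\eps$.

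Let $x\notin E_m$. By Proposition~\ref{split}, the roots of each $\tilde Q_\alpha$ are analytic functions of norm at most $1$ on the ball of level $\ell$ around $x$. Their values at $x$ and $x'$ are then congruent modulo $p^{j-\ell}$. Applying Lemma~\ref{match} at both $x$ and $x'$, we obtain a slope-preserving bijection $\theta\mapsto\theta'$ with
\[
\min_{1\le i\le m}v(\theta(t_i)-\theta'(t_i))=v\Big(\sum_{i=1}^mu_i(\theta(t_i)-\theta'(t_i))\Big)\ge j-\ell.
\]

Finally, $\ell$ does not depend on $m$, and there are only finitely many unions of classes modulo $p^\ell$. So some set $E$ is equal to $E_m$ for infinitely many $m$. Given $x\notin E$ and $x'$, there are only finitely many bijections $\EE(x,h)\to\EE(x',h)$. One of them works for infinitely many $m$, and hence for all of $\T$.
\end{proof}

\begin{proof}[Proof of Part~\ref{higher-cong} of Theorem~\ref{higher}]
Fix $0<\eta<1$. For all integers $s,s'\ge1$, apply Proposition~\ref{cong} with $h=2^s$, $J=2^{s'}$, and $\eps=\eta(ss')^{-2}$. The union of the exceptional sets has measure less than $3\eta$. For arbitrary $h,j\ge1$, choose $s,s'\ge1$ minimal with $2^s\ge h$ and $2^{s'}\ge j$. The corresponding $\ell$ satisfies
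\[
p^\ell\ll h^{6d+1}j\,(ss')^4\eta^{-2}\ll h^{6d+2}j^2\eta^{-2}.
\]
So the statement holds outside a set of measure less than $3\eta$, with a constant $c(\lambda)$ depending only on $\eta$. This constant also absorbs the shift by $2$ between the coordinates $x$ and $\lambda$. Now let $\eta\to0$.
\end{proof}

\subsection{An upper bound for Coleman families}
\label{familysec}

We now work with cusp forms. The ring $\T$ acts on the forms of tame level $N'$ for each $N'\mid N$. In this subsection, ``$h$-good'' means $h$-good for all of these levels at once. Proposition~\ref{slopes} remains true with a larger constant.

Oldforms make the characteristic polynomial of a Hecke operator inseparable, so we begin by removing their multiplicities. Let $B$ be an $h$-good ball and $t\in\T$. Let $Q_{N'}\in\OO(B)[Y]$ be the characteristic polynomial of $t$ on the forms of tame level $N'$ and slope at most $h$, and put
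\[
R_t=\prod_{N'\mid N}Q_{N'}^{\mu(N/N')},
\]
where $\mu$ is the M\"obius function. Call an integer weight $k$ \emph{large} if $k>2h+1$. Every ball contains infinitely many large weights.

\begin{lem}
\label{reduced}
The function $R_t$ is a monic polynomial in $\OO(B)[Y]$ of degree at most $A(h+1)$, with coefficients of norm at most $1$, and $Q_N$ divides a power of it. At a large weight $k\in B$, it specializes to $\prod_\theta(Y-\theta(t))$, where $\theta$ runs once over each distinct eigensystem in $\EE(k,h)$. These eigensystems come from pairwise distinct newforms of level dividing $Np$.
\end{lem}

\begin{proof}
Let $k\in B$ be large. The forms of slope at most $h$ are classical. A newform of level prime to $p$ gives two $U_p$-eigenvalues whose slopes add up to $k-1>2h$, so at most one of them has slope at most $h$. A newform of level divisible by $p$ gives only one. By strong multiplicity one, the eigensystems therefore correspond to distinct newforms. An eigensystem coming from a newform of tame level $N_0$ occurs in tame level $N'$ with multiplicity $\#\{N_1:N_0\mid N_1\mid N'\}$. The formula for $R_t$ at $k$ now follows by M\"obius inversion.

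Divide the numerator of $R_t$ by its denominator with remainder. Both are monic, with coefficients of norm at most $1$. The remainder vanishes at all large weights, so it is zero. In the same way, $Q_N$ divides $R_t^N$ because it does so at all large weights.
\end{proof}

\begin{lem}
\label{etale}
Suppose that $\disc R_t$ is a unit on a ball $B'\subset B$ of level $j$, and that $p^i>A^2(h+1)^2$. Then the forms of slope at most $h$ split over every ball $B''\subset B'$ of level $j+i$.
\end{lem}

\begin{proof}
We may assume that there are such forms. By Proposition~\ref{split}, we have $R_t=\prod_a(Y-g_a)$ on $B''$, and the differences $g_a-g_b$ for $a\neq b$ are units. Since $Q_N$ divides a power of $R_t$, the module of forms of slope at most $h$ over $B''$ is a direct sum of $\T$-stable projective modules $W_a$, with $t-g_a$ nilpotent on $W_a$. By Lemma~\ref{reduced}, the fiber of $W_a$ at a large weight carries exactly one eigensystem. In particular its rank $m_a$ is positive. For $s\in\T$, put
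\[
\Theta_a(s)=\frac1{m_a}\tr(s\mid W_a)\in\OO(B'').
\]
Then $\Theta_a$ is a ring homomorphism and $\det(Y-s\mid W_a)=(Y-\Theta_a(s))^{m_a}$, because these identities hold at all large weights. So the only eigensystem in any fiber of $W_a$ is the specialization of $\Theta_a$. The specializations are pairwise distinct because $\Theta_a(t)=g_a$. Finally, $\Theta_a(U_p)$ has no zeros on the disc $B''$, so its valuation is constant.
\end{proof}

It remains to bound the discriminant at one point, and for this we use its archimedean size.

\begin{lem}
\label{liouville}
For each integer $k\ge2$ there is $t_k\in\T$ such that
\[
v(\disc R_{t_k}(k))\ll k^3\log k
\]
whenever $h<(k-1)/2$ and $B$ is an $h$-good ball containing $k$.
\end{lem}

\begin{proof}
Let $\mathcal F$ be the set of all normalized newforms of weight $k$, level dividing $Np$, and any character. It is Galois-stable and has $\nu\ll k$ elements. For $f\neq g$ in $\mathcal F$, the series
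\[
\sum_{(n,Np)=1}(a_n(f)-a_n(g))q^n
\]
is a cusp form of weight $k$ on $\Gamma_1(N^3p^3)$, and it is nonzero by strong multiplicity one. By the valence formula, it has a nonzero coefficient with $n\le C_1k$, where $C_1$ depends only on $Np$. So
\[
\Delta(b)=\prod_{f\neq g}\ \sum_{\substack{n\le C_1k\\(n,Np)=1}}b_n(a_n(f)-a_n(g)),
\]
with the product over ordered pairs, is a nonzero polynomial of degree at most $\nu^2$ in the variables $b_n$. Choose integers $0\le b_n\le\nu^2$ with $\Delta(b)\neq0$, and let $t_k\in\T$ be an element which acts in weight $k$ as $\sum b_nT_n$.

The number $\Delta(b)$ is a Galois-invariant algebraic integer, so it lies in $\Z$. We have $|a_n(f)|_\infty\le n^k$, so each of its $O(k^2)$ factors has archimedean absolute value at most $\exp(O(k\log k))$. Hence $v(\Delta(b))\ll k^3\log k$. By Lemma~\ref{reduced}, $\disc R_{t_k}(k)$ is, up to sign, the product of some of these factors. The remaining ones are algebraic integers, so the bound follows.
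\end{proof}

\begin{prop}
\label{families}
There is a constant $C$ such that, for $h\ge2$ and $0<\eps<1$, the set of $\kappa\in\XX$ with $\CS(\kappa,h)>j$ has measure at most $\eps$ whenever
\[
p^j\ge Ch^{14}\eps^{-5}\log(h/\eps).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{slopes}, there is $\ell_1$ with $p^{\ell_1}\ll h^3/\eps$ such that all but a proportion at most $\eps/2$ of the balls of level $\ell_1$ are $h$-good. Let $B$ be one of the good balls, and $B'\subset B$ any ball of level $\ell_1+1$. Then $B'$ contains a large weight $k\ll h^3/\eps$. The function $\disc R_{t_k}$ has norm at most $1$ on $B$. By Lemma~\ref{liouville}, its norm on $B'$ is at least $|p|^V$, where we may take
\[
V\ll(h^3/\eps)^3\log(h/\eps)
\]
independently of $B'$.

Let $\ell_2$ and $\ell_3$ be the least nonnegative integers with $Vp^{-\ell_2}\le\eps/2$ and $p^{\ell_3}>A^2(h+1)^2$. By Lemma~\ref{cartan}, the discriminant is a unit on all but a proportion at most $\eps/2$ of the sub-balls of $B'$ of level $\ell_1+1+\ell_2$. By Lemma~\ref{etale}, the forms of slope at most $h$ then split over all but a proportion at most $\eps$ of all balls of level $\ell=\ell_1+1+\ell_2+\ell_3$. Finally,
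\[
p^\ell\ll\frac{h^3}\eps\cdot\frac{h^9\log(h/\eps)}{\eps^4}\cdot h^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Part~\ref{main-upper} of Theorem~\ref{main}]
The bound for $\GM$ was proved in Section~\ref{slopesec}. For $\CS$, apply Proposition~\ref{families} with $h=2^s$ and $\eps=s^{-2}$ for $s\ge2$. By the Borel-Cantelli lemma, almost every $\kappa$ satisfies
\[
\CS(\kappa,2^s)\le14\log_p2^s+O(\log s)
\]
for all large $s$. Since $\CS(\kappa,h)$ is nondecreasing in $h$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
Let $h<(k-1)/2$. By Part~\ref{slopes-all} of Proposition~\ref{slopes}, the weight $k$ lies in an $h$-good ball $B$ of level $j\ll k^2$. The function $\disc R_{t_k}$ has norm at most $1$ on $B$, and its valuation at $k$ is at most an integer $V\ll k^3\log k$. It is therefore a unit on the ball of level $j+V+1$ around $k$. Lemma~\ref{etale} now gives Part~\ref{classical-all}.

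For Part~\ref{classical-most}, consider the integers $k\in[Z,2Z]$ as $Z\to\infty$. Put $h=(2Z)^c$ and $j=\lfloor c'\log_pZ\rfloor$. Since $c'>14c$, Proposition~\ref{families} shows that the set of $\kappa$ with $\CS(\kappa,h)>j$ has measure $o(1)$. This set is a union of classes modulo $(p-1)p^j\le(p-1)Z$, so it contains $o(Z)$ of our integers. All the others satisfy $\CS(k,k^c)\le j\le c'\log_pk$.
\end{proof}

\subsection{A lower bound at every weight}
\label{lowersec}

\begin{proof}[Proof of Part~\ref{main-lower} of Theorem~\ref{main}]
We may assume that $h$ is large. Put $j=\GM(\kappa,h)$, and consider the integers $k\equiv\kappa\pmod{(p-1)p^j}$ with $h+2\le k\le2h+2$. There are at least $\lfloor h/((p-1)p^j)\rfloor$ of them, and they are even if $N\le2$. By the dimension formulas, the $p$-new subspace of $S_k(\Gamma)$ has dimension
\[
\dim S_k(\Gamma)-2\dim S_k(\Gamma_1(N))=(p-1)\dim S_k(\Gamma_1(N))+O(1)\ge ah
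\]
for a constant $a>0$. All its slopes are equal to $(k-2)/2\le h$.

By the definition of $j$, each of these distinct slopes $(k-2)/2$ occurs in the single multiset $\EE(\kappa,h)$, with multiplicity at least $ah$. Comparing with (H2), we find
\[
ah\left\lfloor\frac h{(p-1)p^j}\right\rfloor\le A(h+1).
\]
Hence $p^j\gg h$.
\end{proof}

\section{Geometry over the integer weights}
\label{geometry}

We finish by restating Theorem~\ref{main} on the eigencurve, and by showing that the weights at which the linear prediction fails for arbitrarily large slopes form a set of codimension at least one.

\subsection{The eigencurve near almost every weight}

Let $\mathcal C^{\le h}$ be the locus of slope at most $h$ in the reduced cuspidal eigencurve of tame level $N$ for the Hecke algebra $\T$ (\cite{cm98}, \cite{buz07}). Let $a_p$ be the $U_p$-eigenvalue on it.

\begin{cor}
For almost every $\kappa\in\XX$, there is a constant $c(\kappa)$ such that the following hold for all $h\ge1$, with $j=\lceil15\log_ph+c(\kappa)\rceil$.
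\begin{enumerate}
\item The part of $\mathcal C^{\le h}$ over $D(\kappa,j)$ is a disjoint union of copies of $D(\kappa,j)$, each of constant slope.
\item On each copy, the eigensystems at two weights of $\XX$ which are congruent modulo $(p-1)p^{j+m}$ are congruent modulo $p^m$.
\item On each copy, the logarithmic derivative of $a_p$ with respect to the weight has valuation at least $-j$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{main}, we can choose $c(\kappa)$ so that $\CS(\kappa,h)\le j$ for all $h\ge1$. The homomorphisms $\Theta_a$ then give disjoint sections of the weight map which cover this part of the eigencurve. In the coordinate $y$ on $D(\kappa,j)$, the functions $\Theta_a(t)$ have norm at most $1$ by (H1), which gives the second statement. The function $\Theta_a(U_p)$ has constant absolute value, so its logarithmic derivative in $y$ has norm at most $1$. This gives the third.
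\end{proof}

\subsection{The exceptional weights}

\begin{thm}
Let $\delta>0$. In the setting of Theorem~\ref{higher}, the set of $\lambda\in\XX^r$ such that $\GM(\lambda,h)>\delta h$ for arbitrarily large $h$ has Hausdorff dimension at most $r-1$. For cusp forms, the corresponding set has Hausdorff dimension $0$.
\end{thm}

\begin{proof}
Such a weight lies in infinitely many of the sets
\[
E_j=\{\lambda:\GM(\lambda,(j+1)/\delta)>j\}.
\]
By Proposition~\ref{slopes}, $E_j$ is a union of $O_\delta(j^{2d+1}p^{(r-1)j})$ classes modulo $(p-1)p^j$, each of diameter $p^{-j}$. The series $\sum_jj^{2d+1}p^{(r-1-s)j}$ converges for every $s>r-1$, so the set has $s$-dimensional Hausdorff measure zero. For cusp forms, take $r=d=1$.
\end{proof}

\end{document}
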